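\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\HS}{\mathfrak S^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[An ordered trilinear estimate and the KP-I equation]{An ordered trilinear estimate and the global theory of the KP-I equation in the critical space and in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

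\begin{abstract}
In this article we study a resonant quadratic dispersive equation in two space dimensions, where the trilinear restriction estimate is at its endpoint. We prove that the KP-I equation is globally well-posed and scatters for small data in the scaling critical space $\dot H^{-\frac12,0}(\R^2)$, and that its flow there is analytically conjugate to the linear flow. We also prove that it is globally well-posed in $L^2(\R^2)$, for data of any size.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we are concerned with quadratic dispersive equations that have three-wave resonances, and with initial data that carry no spatial weights. In three space dimensions, Bejenaru, Borges and Chan \cite{BBC} recently obtained such a global theory for the quadratic NLS in its critical space. They transferred the trilinear restriction estimates of \cite{Be,BC} to the space $V^2$, and they proposed that other resonant problems should be accessible as well. Their argument uses a gain which is specific to $\R^{3+1}$: because of curvature, a product of three transversal waves lies in $L^r$ for some $r<1$. In $\R^{2+1}$ the exponent $r=1$ is the endpoint \cite{BCT}, and curvature does not improve it.

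The standard resonant model in two space dimensions is the KP-I equation
\begin{equation}\label{KP}
\partial_tu=X(u):=Lu-3\partial_x(u^2),\qquad L=-\partial_x^3+3\partial_x^{-1}\partial_y^2,\qquad u(0)=u_0,
\end{equation}
for a real function $u(t,x,y)$. It is invariant under $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$, and the critical Sobolev space is
\[
\cH=\dot H^{-\frac12,0}(\R^2),\qquad \|u\|_\cH^2=\frac1{8\pi^2}\int|\xi|^{-1}|\hat u(\xi,\eta)|^2d\xi d\eta .
\]
By a \emph{solution} we mean a real $u\in C(I;L^2)$ which satisfies the Duhamel formula for \eqref{KP} in $H^{-3}$. A solution is \emph{regular} if it belongs to $C(I;H^2)\cap L^\infty_{loc}(I;H^3)$.

Reversing the sign of $\partial_x^{-1}\partial_y^2$ gives KP-II, which has no resonances. For KP-II, Bourgain \cite{Bo} proved global well-posedness in $L^2$, and Hadac, Herr and Koch \cite{HHK} proved small data scattering in $\cH$. To the best of our knowledge, both statements have been open for KP-I. We recall what is known.

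Molinet, Saut and Tzvetkov \cite{MST1} showed that the KP-I flow is not $C^2$ in any inhomogeneous anisotropic Sobolev space; see also \cite{KoTz}. Global well-posedness was obtained in \cite{MST2,Ke} in spaces controlled by higher conservation laws, and by Ionescu, Kenig and Tataru \cite{IKT} in the energy space. Local well-posedness in $H^{s,0}$ is known for $s\geq1$ by \cite{GPW}, for $s>\frac34$ by \cite{GM}, and for $s>\frac12$ by \cite{Gu}. The last range is a full derivative above scaling. The known results on scattering and asymptotics require weighted data; see \cite{HN,HIT} and, by inverse scattering, \cite{Zh,DLP}.

Our first result takes the place of the transference theorem of \cite{BBC}. Let $P=-i\partial_x$. We view $u(\cdot,y)$ as a multiplication operator on $L^2(\R_x)$ and set
\[
\tilde u(y)=e^{iyP^2}u(\cdot,y)e^{-iyP^2},\qquad A_n(u)=\int_{y_1>\dots>y_n}\tilde u(y_1)\cdots\tilde u(y_n)\,dy_1\cdots dy_n .
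\]
These operators are defined for $u$ in the dense subspace $\cH_0\subset\cH$ of functions whose Fourier transform in $x$ is bounded and compactly supported in $(\xi,y)$. We write $\HS$ for the Hilbert--Schmidt class.

\begin{theorem}\label{T1}
There is a constant $C$ such that $\|A_n(u)\|_{\HS}\leq C^n\|u\|_\cH^n$ for all $n\geq1$ and all complex valued $u\in\cH_0$.
\end{theorem}

The essential case is $n=2$. By duality, it says that the trilinear estimate for free KP-I waves survives the insertion of the cutoff $y_1>y_2$. This is an $L^2$ endpoint at which the Christ--Kiselev lemma does not apply. As an application we obtain the critical theory.

\begin{theorem}\label{T2}
There are an open neighborhood $\cU$ of $0$ in the real space $\cH$, and a real analytic diffeomorphism $\cB$ of $\cU$ onto a ball centered at $0$, such that the flow $\Psi_t=\cB^{-1}e^{tL}\cB$ has the following properties.
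\begin{enumerate}[(i)]
\item If $u_0\in\cU$ and $\nabla^ju_0\in\cH$ for $j\leq4$, then $\Psi_tu_0$ is the unique regular solution of \eqref{KP} on $\R$.
\item The map $u_0\mapsto(\Psi_tu_0)_{t\in\R}$ is real analytic and Lipschitz from $\cU$ to $C_b(\R;\cH)$. In particular it is the only continuous extension of the solution map in (i).
\item For every $u_0\in\cU$ there are $u_\pm\in\cH$ such that $\|\Psi_tu_0-e^{tL}u_\pm\|_\cH\to0$ as $t\to\pm\infty$. Every sufficiently small real $u_+$ (or $u_-$) comes from exactly one $u_0\in\cU$.
\end{enumerate}
\end{theorem}

Smallness is necessary in (iii), since the lump solitons belong to $\cH$. There is no conflict with \cite{MST1}, whose examples have very low frequency components that are large in $\cH$.

The second main result concerns data of any size. Let $\Pi_R$ be the Fourier projection onto the set $\{\max(|\xi|,|\eta/\xi|)\leq R\}$.

\begin{theorem}\label{T3}
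The equation \eqref{KP} is globally well-posed in the real space $L^2(\R^2)$. Precisely, there is a jointly continuous group $\Phi:\R\times L^2\to L^2$ with the following properties.
\begin{enumerate}[(i)]
\item $u(t)=\Phi_tu_0$ is a solution of \eqref{KP}, and $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$.
\item Every solution $v$ with $v,\partial_xv\in L^1_{loc}(I;L^\infty)$ and $0\in I$ satisfies $v(t)=\Phi_tv(0)$.
\item $\sup_{t\in\R}\|(1-\Pi_R)\Phi_tu_0\|_{L^2}\to0$ as $R\to\infty$, uniformly for $u_0$ in compact sets.
\end{enumerate}
\end{theorem}

Kenig \cite{Ke} constructed global solutions with the property in (ii) whenever $u_0$, $\partial_x^2u_0$, $\partial_x^{-1}\partial_yu_0$ and $\partial_x^{-2}\partial_y^2u_0$ are in $L^2$. Such data are dense, so $\Phi$ is the only continuous extension of the classical flow.

\begin{corollary}\label{C4}
If $u_0\in\cU\cap L^2$, then $\Psi_tu_0=\Phi_tu_0$, and the scattering in Theorem \ref{T2} also holds in $L^2$.
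\end{corollary}

We point out three limitations. For data in $\cU\setminus L^2$, the solution is understood as a limit of regular solutions. We do not claim uniqueness in the whole class $C(\R;L^2)$. Finally, unlike \cite{BBC}, we use the Lax pair, so our proofs do not cover non-integrable perturbations of \eqref{KP}.

\subsection{Notation}
We write $A\les B$ if $A\leq CB$ with an absolute constant $C$, and $A\approx B$ if also $B\les A$. The Fourier transform is $\hat u=\int e^{-i(x\xi+y\eta)}u\,dxdy$, and $\mathcal F_x$ is the transform in $x$ alone. The pairing $\la f,g\ra=\int fg\,dxdy$ is bilinear, and gradients of functionals refer to it. We abbreviate $\|\cdot\|_r=\|\cdot\|_{L^r(\R^2)}$. For an interval $I$, $\one_I$ denotes multiplication by $\one_I(y)$, which is an orthogonal projection on $\cH$. For $\xi\neq0$ we use the coordinates
\begin{equation}\label{pq}
p=\tfrac12(\xi-\eta/\xi),\quad q=-\tfrac12(\xi+\eta/\xi),\qquad\text{so that}\quad \xi=p-q,\quad\eta=q^2-p^2 .
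\end{equation}
Functions of $(p,q)$ act as Fourier multipliers. Note that $\Pi_R=\one_{\{|p|+|q|\leq R\}}$.

\subsection{AI declaration}
The arguments and the text of this paper were produced by an AI system.

\section{Outline of the strategy}

\subsection{The critical theory}
The Lax operator of \eqref{KP} is $i\partial_y+\partial_x^2+u$, a Schr\"odinger operator in which $y$ plays the role of time. Its scattering operator is $S(u)=I+\sum i^nA_n(u)$. It is classical that $S$ evolves linearly under KP-I \cite{Ma,Zh}. The first term $A_1$ is an isometry of $\cH$ onto $\HS$; this is a dual form of the bilinear identity of Ozawa and Tsutsumi \cite{OT}. So Theorem \ref{T1} makes $\log S$ a change of coordinates near $0\in\cH$ which linearizes the equation.

To prove Theorem \ref{T1} we bisect the $y$-axis, following Christ and Kiselev \cite{CK}. With two $L^2$ factors, each generation of intervals contributes $O(1)$ and the sum diverges. The new observation is that, in a trace of three factors, one of the three values of $y$ always lies between the other two. All three factors then localize to the same interval, and the generations sum geometrically. The passage from $n=2$ to all $n$ follows \cite{CK} and Lyons' extension theorem \cite{Ly}. Schatten bounds for such series with potentials in Lebesgue spaces appear in \cite{FLLS}, and propagators with rough time dependent potentials have also been studied by Hadama.

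\subsection{The $L^2$ theory}
For $u\in L^2$ the operator $S(u)$ need not exist, so we move the spectral parameter off the real axis. We then follow the method of commuting flows, introduced for KdV by Killip and Vi\c san \cite{KV}. The main task is to construct the commuting Hamiltonians on $L^2(\R^2)$, where the Jost function may be unbounded for two different reasons. At low frequency the Lax operator behaves like $\bar\partial$, for which $L^2$ potentials are critical (compare \cite{NRT}). We remove this part by an exponential factor, as in the classical similarity principle. At high frequency we keep the equation linear, and use local smoothing and maximal function norms of the type in \cite{KPV}.

\section{Resonance analysis}\label{s:res}

The symbol of $L$ is $i\omega$, where $\omega=\xi^3+3\eta^2/\xi=4(p^3-q^3)$. This parametrization is classical \cite{ZS}. It shows that the resonant triples are those of the form $(p,q),(q,r),(r,p)$, up to order. The normal to the characteristic surface is parallel to $(1,12pq,6(p+q))$. Hence the determinant of the three normals is a multiple of $\xi_1\xi_2\xi_3$, and the resonances are transversal, as in \cite{BBC}.

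Write $A=A_1$. On the Fourier side, $\tilde u(y)$ and $A(u)$ have the kernels
\begin{equation}\label{ker}
\tfrac1{2\pi}e^{iy(p^2-q^2)}\mathcal F_xu(p-q,y)\qquad\text{and}\qquad\tfrac1{2\pi}\hat u(p-q,q^2-p^2).
\end{equation}
Since $d\xi d\eta=2|\xi|\,dpdq$, the map $A$ extends to a unitary map from the complex space $\cH$ onto $\HS$, and
\begin{equation}\label{Aprop}
A(\bar u)=A(u)^*,\qquad A(e^{tL}u)=e^{4itP^3}A(u)e^{-4itP^3}.
\end{equation}
In particular
\begin{equation}\label{LW}
|\tr\big(A(u_1)A(u_2)A(u_3)\big)|\leq\|u_1\|_\cH\|u_2\|_\cH\|u_3\|_\cH .
\end{equation}
Formally, $\int\prod_je^{tL}u_j\,dxdydt$ is a constant times the sum of this trace and the one with $u_2,u_3$ exchanged. Thus \eqref{LW} is the nonlinear Loomis--Whitney inequality \cite{BCW,BHT} for KP-I; compare \cite{IKT}.

We need the trace in terms of the variables $y_j$. Let $u_1,u_2,u_3\in\cH_0$ and $f_j=\mathcal F_xu_j$, and assume that $f_3$ vanishes near $\xi=0$. For $E\subset\R^3$ set
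\[
\Lambda_E(u_1,u_2,u_3)=\frac1{8\pi^2}\int\one_E(y_1,y_2,y_3)\,e^{i\xi_1\xi_2(y_1-y_2)}\prod_{j=1}^3f_j(\xi_j,y_j)\,\frac{d\xi_1d\xi_2dy_1dy_2}{|\xi_3|},
\]
where $(\xi_3,y_3)$ is determined by
\begin{equation}\label{constr}
\xi_1+\xi_2+\xi_3=0,\qquad\xi_1y_1+\xi_2y_2+\xi_3y_3=0 .
\end{equation}
The integral converges absolutely. Let $A_2(u_1,u_2)=\int_{y_1>y_2}\tilde u_1(y_1)\tilde u_2(y_2)\,dy_1dy_2$. This operator equals $\int\tilde u_1(y)A(\one_{(-\infty,y)}u_2)\,dy$, so it belongs to $\HS$.

\begin{lemma}\label{Ltrace}
We have $\Lambda_{\R^3}=\tr\big(A(u_1)A(u_2)A(u_3)\big)$ and $\Lambda_{\{y_1>y_2\}}=\tr\big(A_2(u_1,u_2)A(u_3)\big)$.
\end{lemma}

\begin{proof}
By \eqref{ker}, the kernel of $\tilde u_1(y_1)\tilde u_2(y_2)$ at $(q+\xi,q)$ is
\[
\frac1{4\pi^2}\int f_1(\xi_1,y_1)f_2(\xi_2,y_2)\,e^{2iq(\xi_1y_1+\xi_2y_2)+iy_1(\xi^2-\xi_2^2)+iy_2\xi_2^2}\,d\xi_2,\qquad\xi_1=\xi-\xi_2 .
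\]
The kernel of $A(u_3)$ at $(q,q+\xi)$ is $\frac1{2\pi}\int f_3(-\xi,y_3)e^{-iy_3(2q\xi+\xi^2)}dy_3$. Integrate the first kernel over $(y_1,y_2)$ in the relevant region, multiply by the second, and apply Plancherel's theorem in $q$ for fixed $\xi_1,\xi_2$. This gives the factor $\pi/|\xi|$ and sets $y_3=(\xi_1y_1+\xi_2y_2)/\xi$. The remaining phase is $\xi_1\xi_2(y_1-y_2)$.
\end{proof}

\section{The main trilinear estimate}

\begin{proposition}\label{Ptri}
\begin{enumerate}[(i)]
\item $\|A_2(u_1,u_2)\|_{\HS}\les\|u_1\|_\cH\|u_2\|_\cH$. Hence $A_2$ extends to $\cH\times\cH$.
\item For a partition $\mathcal I$ of $\R$ into finitely many intervals, and $u\in\cH$,
\[
\|A_2(u)-M_{\mathcal I}(u)\|_{\HS}\les\|u\|_\cH\max_{I\in\mathcal I}\|\one_Iu\|_\cH .
\]
Here $M_{\mathcal I}(u)$ is a finite sum of terms $AT_3A^{-1}\big(A(T_1u)A(T_2u)\big)$. Each $T_j$ is one of the projections $\one_{\{\pm\xi>0\}}$, possibly multiplied by some $\one_I$ with $I\in\mathcal I$. The form of the sum depends only on the number of intervals.
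\end{enumerate}
\end{proposition}

We first deduce the bound for all iterates.

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $u\in\cH_0$ and $\epsilon>0$. Consider the finite measure without atoms
\[
\nu(I)=\|\one_Iu\|_\cH^2+\epsilon\int_I\|u(\cdot,y)\|_{L^\infty}dy .
\]
Let $c_n$ be the least constant such that $\|A_n(\one_Iu)\|_{\HS}\leq c_n\nu(I)^{n/2}$ for all intervals $I$. It is finite: estimating the first $n-1$ factors in operator norm gives the bound $(\nu(I)/\epsilon)^{n-1}\nu(I)^{1/2}$. Also $c_1\leq1$, and $c_2\les1$ by Proposition \ref{Ptri}.

Split $I$ into a left part $I^-$ and a right part $I^+$ of equal measure. Then
\[
A_n(\one_Iu)=A_n(\one_{I^+}u)+A_n(\one_{I^-}u)+\sum_{j=1}^{n-1}A_j(\one_{I^+}u)A_{n-j}(\one_{I^-}u),
\]
so $(2^{n/2}-2)c_n\leq\sum_{j=1}^{n-1}c_jc_{n-j}$. For $n\geq3$ this gives $c_n\leq2\sum c_jc_{n-j}$. Comparison with the Catalan numbers yields $c_n\leq C^n$ with an absolute constant $C$. Now take $I=\R$ and let $\epsilon\to0$.
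\end{proof}

\begin{proof}[Proof of Proposition \ref{Ptri}]
(i) By duality and Lemma \ref{Ltrace}, it suffices to show that $|\Lambda_{\{y_1>y_2\}}|\les1$ when $\|u_j\|_\cH\leq1$. After splitting each $u_j$, we may assume that each $\xi_j$ has a fixed sign. By \eqref{constr} the signs are not all equal. So two indices $\alpha,\beta$ have the same sign, and the third index $\gamma$ has the opposite one. Then \eqref{constr} reads
\begin{equation}\label{convex}
y_\gamma=\frac{|\xi_\alpha|y_\alpha+|\xi_\beta|y_\beta}{|\xi_\alpha|+|\xi_\beta|},
\end{equation}
and $y_\gamma$ lies between $y_\alpha$ and $y_\beta$. We take $(\alpha,\beta)=(1,2)$, $(1,3)$ or $(3,2)$ according as $\gamma=3$, $2$ or $1$. In each case the condition $y_1>y_2$ is equivalent to $y_\alpha>y_\beta$.

Choose a probability measure $\nu$ with positive density such that $\|\one_Iu_1\|_\cH^2\leq2\nu(I)$ for all $I$. Bisect $\R$ repeatedly with respect to $\nu$. Let $\mathcal I_k$ be the set of intervals of measure $2^{-k}$ so obtained, and let $I^\mp$ be the left and right halves of $I$. The set $\{y_\alpha>y_\beta\}$ is the disjoint union of the sets $\{y_\alpha\in I^+,\ y_\beta\in I^-\}$, over $k\geq0$ and $I\in\mathcal I_k$.

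On such a set, \eqref{convex} forces $y_\gamma\in I$. Its contribution is therefore $\Lambda_{\R^3}$ evaluated at $\one_{I^+}u_\alpha$, $\one_{I^-}u_\beta$ and $\one_Iu_\gamma$. By \eqref{LW} and the Cauchy--Schwarz inequality,
\[
|\Lambda_{\{y_1>y_2\}}|\leq\sum_{k\geq0}\sum_{I\in\mathcal I_k}\|\one_Iu_1\|_\cH\|\one_Iu_2\|_\cH\|\one_Iu_3\|_\cH\leq\sum_{k\geq0}2^{\frac{1-k}2}\les1 .
\]

(ii) By density let $u\in\cH_0$. Take $u_1=u_2=u$ and split the signs as before. The part of $\{y_\alpha>y_\beta\}$ where $y_\alpha$ and $y_\beta$ lie in different intervals of $\mathcal I$ is a finite union of product sets. These give $M_{\mathcal I}(u)$, once the projections acting on $u_3$ are moved across the trace. On the remaining part, $y_1,y_2,y_3$ all lie in one $I\in\mathcal I$, by \eqref{convex}. By (i), its contribution is at most a constant times
\[
\sum_{I\in\mathcal I}\|\one_Iu\|_\cH^2\|\one_Iu_3\|_\cH\leq\|u\|_\cH\|u_3\|_\cH\max_{I\in\mathcal I}\|\one_Iu\|_\cH.\qedhere
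\]
\end{proof}

\section{The scattering operator and the proof of Theorem \ref{T2}}

\subsection{The linearizing map}
By Theorem \ref{T1} and polarization, each $A_n$ extends to a bounded homogeneous polynomial on $\cH$. The series
\[
S(u)-I=\sum_{n\geq1}i^nA_n(u)
\]
defines a holomorphic map from a ball in the complex space $\cH$ into $\HS$.

For $u\in\cH_0$, let $U(b,a)$ be the propagator of $\partial_y\psi=(i\partial_x^2+iu)\psi$. If $u$ is supported in $a<y<b$, then $S(u)=e^{ibP^2}U(b,a)e^{-iaP^2}$. By density we obtain three properties for all small $u\in\cH$. First, $S(u)$ is unitary if $u$ is real. Second,
\begin{equation}\label{mult}
S(u)=S(\one_{(c,\infty)}u)\,S(\one_{(-\infty,c)}u),\qquad c\in\R .
\end{equation}
Third, translating $u$ in $x$ or $y$ conjugates $S(u)$ by the same unitary operator as $A(u)$.

Define $\cB(u)=A^{-1}(-i\log S(u))$, using the power series of the logarithm. This map is holomorphic near $0$, commutes with translations, preserves real functions, and satisfies $\cB(u)=u+O(\|u\|_\cH^2)$. Fix $\varrho>0$ so small that $\cB-\mathrm{id}$ is $\frac12$-Lipschitz on the complex ball $\{\|u\|_\cH<\varrho\}$. Then $\cB$ has a holomorphic inverse on $\{\|z\|_\cH<\varrho/2\}$, with $\|\cB^{-1}z\|_\cH\leq2\|z\|_\cH$. We set
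\[
\cU=\{u\text{ real}:\ \|u\|_\cH<\varrho,\ \|\cB(u)\|_\cH<\varrho/4\},\qquad\Psi_t=\cB^{-1}e^{tL}\cB .
\]
By the Cauchy estimates, all derivatives of $\Psi_t$ are bounded on $\cU$, uniformly in $t$. The analyticity and the Lipschitz bound in Theorem \ref{T2}(ii) follow.

\subsection{Identification with the KP-I flow}

\begin{lemma}\label{Lconj}
If $u$ is a regular solution with $u_0\in\cU$, then $u(t)=\Psi_tu_0$.
\end{lemma}

\begin{proof}
Let $\mathcal N(v)=A^{-1}(S(v)-I)$. We claim that for real $v$ in the range of $\Pi_R$ with $\|v\|_\cH<\varrho$, the function $\mathcal N(v)$ is in the domain of $L$ in $\cH$, and
\begin{equation}\label{lax}
D\mathcal N(v)[X(v)]=L\mathcal N(v).
\end{equation}
Suppose first that $v$ is real and $\mathcal F_xv\in C_c^\infty(\{\xi\neq0\})$. Then $v,X(v)\in\cH_0$. Set
\[
\mathcal K=i\partial_x^2+iv,\qquad\mathcal M=-4\partial_x^3-6v\partial_x-3v_x+3i\partial_x^{-1}v_y .
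\]
A direct computation gives the Lax identity $\partial_y\mathcal M-[\mathcal K,\mathcal M]=iX(v)$. So, on $H^\infty(\R_x)$, the derivative of $U(b,a)$ in the direction $X(v)$ is
\[
\int_a^bU(b,y)\,iX(v)\,U(y,a)\,dy=\int_a^b\partial_y\big(U(b,y)\mathcal M(y)U(y,a)\big)dy=[4iP^3,U(b,a)] .
\]
Here we used that $\mathcal M=4iP^3$ outside the support of $v$. In terms of kernels, this is \eqref{lax}.

Next note that
\begin{equation}\label{alg}
\|\partial_x(v_1v_2)\|_\cH\les\|v_1\|_{H^2}\|v_2\|_{H^2}.
\end{equation}
Given $v$ as in the claim, cut off small $|\xi|$, mollify $\hat v$, and then cut off large $|y|$. This gives functions $v_n$ of the previous type with $v_n\to v$ in $\cH\cap H^2$ and $Lv_n\to Lv$ in $\cH$. Since $L$ is closed, the claim follows.

Now let $u$ be a regular solution. By \eqref{alg} and the Duhamel formula, $u$ is continuous in $\cH$. Consider a compact interval containing $0$ on which $\|u(t)\|_\cH<\varrho$. The function $u_R=\Pi_Ru$ satisfies $\partial_tu_R=X(u_R)+e_R$, where
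\[
e_R=3\partial_x(u_R^2)-3\Pi_R\partial_x(u^2)\to0\quad\text{in }C_t\cH\text{ as }R\to\infty .
\]
By \eqref{lax}, $\partial_t\mathcal N(u_R)=L\mathcal N(u_R)+D\mathcal N(u_R)[e_R]$. In the limit we get $\mathcal N(u(t))=e^{tL}\mathcal N(u_0)$. By \eqref{Aprop} this means $S(u(t))=e^{4itP^3}S(u_0)e^{-4itP^3}$, and so $\cB(u(t))=e^{tL}\cB(u_0)$. In particular $\|u(t)\|_\cH\leq\varrho/2$, and a continuity argument removes the restriction on the interval.
\end{proof}

Let $u_0$ be as in Theorem \ref{T2}(i). Its translates form a $C^4$ family in $\cH$, and $\Psi_t$ commutes with translations. By the chain rule, $\nabla^j\Psi_tu_0$ is bounded in $\cH$ for $j\leq4$, uniformly in $t$. Since $\|f\|_2^2\les\|f\|_\cH\|f_x\|_\cH$, we get $\sup_t\|\Psi_tu_0\|_{H^3}<\infty$.

By Lemma \ref{Lconj}, the local regular solution of Lemma \ref{Lloc} equals $\Psi_tu_0$. It can therefore be continued indefinitely, with time steps of fixed length. This proves (i). The data in (i) are dense in $\cU$, which completes (ii).

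\subsection{Scattering}
We treat $t\to+\infty$; the other direction is the same. Let $V=-6\eta/\xi$ be the group velocity in the $y$ direction. For every interval $I$,
\begin{equation}\label{vel}
e^{-tL}\one_{tI}\,e^{tL}\longrightarrow\one_I(V)\quad\text{strongly on }\cH .
\end{equation}
Indeed, $e^{-tL}(y/t)e^{tL}=V+y/t$ converges to $V$ on the common core $\{\hat u\in C_c^\infty(\xi\neq0)\}$. Hence it converges in the strong resolvent sense, and $V$ has no eigenvalues; see \cite[Theorems VIII.24--25]{RS}. Moreover, for fixed $w\in\cH$ there are finite partitions $\mathcal I$ for which $\max_{I\in\mathcal I}\|\one_I(V)w\|_\cH$ is arbitrarily small.

Define
\[
A_{2,t}(w)=e^{-4itP^3}A_2(e^{tL}w)e^{4itP^3},\qquad S_t(w)=e^{-4itP^3}S(e^{tL}w)e^{4itP^3}.
\]
Apply Proposition \ref{Ptri}(ii) to $e^{tL}w$ and the partition $t\mathcal I$. By \eqref{Aprop} and \eqref{vel}, the contribution of $M_{t\mathcal I}$ to $A_{2,t}(w)$ converges in $\HS$. The error has upper limit $\les\|w\|_\cH\max_I\|\one_I(V)w\|_\cH$. Hence $A_{2,t}(w)$ converges in $\HS$ for every $w\in\cH$.

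Now let $w$ be real with $\|w\|_\cH<\varrho$. Let $I_1<\dots<I_m$ be a partition, and set $w_{j,t}=e^{-tL}\one_{tI_j}e^{tL}w$. By \eqref{mult}, $S_t(w)=S_t(w_{m,t})\cdots S_t(w_{1,t})$. Each factor is unitary, and in $\HS$ we have
\[
S_t(w_{j,t})-I=iA(w_{j,t})-A_{2,t}(w_{j,t})+O(\|w_{j,t}\|_\cH^3).
\]
The first two terms converge, by \eqref{vel} and the equicontinuity of the maps $A_{2,t}$. Telescoping the products gives
\[
\limsup_{t,t'\to\infty}\|S_t(w)-S_{t'}(w)\|_{\HS}\les\sum_j\|\one_{I_j}(V)w\|_\cH^3\leq\|w\|_\cH^2\max_j\|\one_{I_j}(V)w\|_\cH .
\]
The right side can be made arbitrarily small. Therefore $F_t(w):=e^{-tL}\cB(e^{tL}w)$ converges in $\cH$ to a limit $F_+(w)$.

The maps $F_t-\mathrm{id}$ and $F_+-\mathrm{id}$ are $\frac12$-Lipschitz and vanish at $0$. Given $u_0\in\cU$, let $u_+$ be the solution of $F_+(u_+)=\cB(u_0)$ provided by the contraction principle. Since $F_t(e^{-tL}\Psi_tu_0)=\cB(u_0)$, we obtain
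\[
\|e^{-tL}\Psi_tu_0-u_+\|_\cH\leq2\|F_+(u_+)-F_t(u_+)\|_\cH\to0 .
\]
Conversely, a real $u_+$ with $\|u_+\|_\cH<\varrho/8$ comes from $u_0=\cB^{-1}F_+(u_+)$ and from no other element of $\cU$. This completes the proof of Theorem \ref{T2}. \qed

\section{Commuting flows and the proof of Theorem \ref{T3}}

For $\kappa\in\R\setminus\{0\}$ set
\[
m_\kappa=\frac1{2(\kappa+ip)(\kappa+iq)},\qquad\sigma_\kappa(u)=\Big\|\min\Big(1,\frac{|p|+|q|}{|\kappa|}\Big)u\Big\|_2 .
\]
The following result is proved in Section \ref{s:jost}.

\begin{proposition}\label{Pbeta}
There is $\delta>0$ such that for every $\kappa\neq0$ there is a translation invariant holomorphic function $\beta_\kappa$ on the complex ball $D_\kappa=\{\|u\|_2<\delta|\kappa|^{1/2}\}$ with the following properties. For real $u$ we have $\beta_{-\kappa}(u)=\overline{\beta_\kappa(u)}$, and:
\begin{enumerate}[(i)]
\item $\partial_x\nabla\beta_\kappa:D_\kappa\to L^2$ is holomorphic, with bounded derivative;
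\item $|\beta_\kappa(u)-\frac12\la u,m_\kappa u\ra|\les|\kappa|^{-5/2}\|u\|_2^3$;
\item for almost every $(\xi,\eta)$,
\[
\Big|\kappa^4\big(\widehat{\nabla\beta_\kappa(u)}-m_\kappa\hat u\big)-\tfrac38\widehat{u^2}\Big|\les\|u\|_2\Big(\sigma_\kappa(u)+\frac{\|u\|_2^2}{|\kappa|^{1/2}}+\frac{|p|+|q|}{|\kappa|}\|u\|_2\Big);
\]
\item $\la\nabla\beta_\kappa,\partial_x\nabla\beta_\varkappa\ra=0$ on $D_\kappa\cap D_\varkappa$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $M>0$. We work with real $u$ such that $\|u\|_2\leq M$, and with $\kappa,\varkappa\geq\kappa_0:=(2M/\delta)^2$. The functional $b_\kappa=\frac12(\beta_\kappa+\beta_{-\kappa})$ is real. We set $Y_\kappa=\partial_x\nabla b_\kappa$.

\emph{Step 1: the approximate flows.} Translation invariance gives $\la u,Y_\kappa(u)\ra=0$, first for $u\in C_c^\infty$ and then by density. By Proposition \ref{Pbeta}(i), $Y_\kappa$ generates a global flow, which preserves $\|u\|_2$ and commutes with translations. By (iv) it also preserves every $b_\varkappa$.

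Differentiate $\la\nabla b_\kappa,\partial_x\nabla b_\varkappa\ra=0$ and use the symmetry of the Hessians. This gives $(\nabla^2b_\kappa)Y_\varkappa=(\nabla^2b_\varkappa)Y_\kappa$. Applying $\partial_x$, we see that the Lie bracket of $Y_\kappa$ and $Y_\varkappa$ vanishes, so their flows commute. Define
\[
X_\kappa(u)=4\kappa^2\partial_xu-8\kappa^4Y_\kappa(u).
\]
Its flow $\Phi^\kappa_t$ is the flow of $-8\kappa^4Y_\kappa$ followed by a translation in $x$. The flows $\Phi^\kappa$ are jointly continuous, commute with each other, and preserve $\|u\|_2$ and every $b_\varkappa$.

\emph{Step 2: equicontinuity.} Consider the multiplier
\[
\rho_\kappa=1-\kappa^2(m_\kappa+m_{-\kappa})=\frac{\kappa^2(p^2+pq+q^2)+p^2q^2}{(\kappa^2+p^2)(\kappa^2+q^2)}\approx\min\Big(1,\frac{p^2+q^2}{\kappa^2}\Big).
\]
By Proposition \ref{Pbeta}(ii),
\[
\|u\|_2^2-4\kappa^2b_\kappa(u)=\la u,\rho_\kappa u\ra+O(\kappa^{-1/2}M^3),\qquad\la u,\rho_\kappa u\ra\approx\sigma_\kappa(u)^2 .
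\]
Let $K$ be a compact subset of our ball. Let $K^*$ be the set of real $v$ that have the same $L^2$ norm, and the same values of all $b_\kappa$, as some $u\in K$. This set is closed and invariant under every $\Phi^\kappa$. Moreover
\begin{equation}\label{equi}
\sup_{v\in K^*}\|(1-\Pi_\kappa)v\|_2^2\leq\sup_{v\in K^*}\sigma_\kappa(v)^2\les\sup_{u\in K}\sigma_\kappa(u)^2+\kappa^{-1/2}M^3\to0\quad\text{as }\kappa\to\infty .
\end{equation}

\emph{Step 3: convergence of the vector fields.} The linear part of $X_\kappa$ has symbol $4i\xi\kappa^2\rho_\kappa$. On $\{|p|+|q|\leq R\}$ it converges uniformly to $4i\xi(p^2+pq+q^2)=i\omega$. This set is bounded in the $(\xi,\eta)$ plane. So Proposition \ref{Pbeta}(iii) and \eqref{equi} show that the nonlinear part of $\Pi_RX_\kappa(v)$ converges to $-3\Pi_R\partial_x(v^2)$ in $L^2$, uniformly on $K^*$. Thus for each $R$,
\begin{equation}\label{vf}
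\sup_{v\in K^*}\|\Pi_R(X_\kappa(v)-X(v))\|_2\to0\quad\text{as }\kappa\to\infty .
\end{equation}

\emph{Step 4: convergence of the flows.} For $u\in K$, the curve $v(s)=\Phi^\kappa_s\Phi^\varkappa_{t-s}u$ lies in $K^*$. Since the flows commute, $\partial_s\Pi_Rv=\Pi_R(X_\kappa-X_\varkappa)(v)$. Hence
\[
\|\Phi_t^\kappa u-\Phi_t^\varkappa u\|_2\leq|t|\sup_{v\in K^*}\|\Pi_R(X_\kappa-X_\varkappa)(v)\|_2+2\sup_{v\in K^*}\|(1-\Pi_R)v\|_2 .
\]
Let $\kappa,\varkappa\to\infty$ and then $R\to\infty$. By \eqref{equi} and \eqref{vf}, $\Phi^\kappa_tu$ converges to a limit $\Phi_tu$, uniformly for bounded $t$ and $u\in K$.

It follows that $\Phi$ is jointly continuous, satisfies the group law, and preserves $\|u\|_2$ and $K^*$. So (iii) follows from \eqref{equi}. The map $\Pi_RX$ is continuous on $L^2$. By \eqref{vf}, $u(t)=\Phi_tu_0$ therefore satisfies $\partial_t\Pi_Ru=\Pi_RX(u)$ for every $R$, which gives the Duhamel formula. This proves (i). Part (ii) is Lemma \ref{Lws}.
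\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
For large $R$, the data $\Pi_Ru_0$ satisfy the hypothesis of Theorem \ref{T2}(i), so $\Psi_t\Pi_Ru_0=\Phi_t\Pi_Ru_0$. They converge to $u_0$ in both $\cH$ and $L^2$, which gives the first claim. Since $\|\Pi_Rf\|_2\les R^{1/2}\|f\|_\cH$, the function $\Pi_Re^{-tL}\Phi_tu_0$ converges in $L^2$ as $t\to\pm\infty$. The remainder is uniformly small by Theorem \ref{T3}(iii).
\end{proof}

\section{The resolution space and the proof of Proposition \ref{Pbeta}}\label{s:jost}

We first construct $\beta=\beta_1$, and obtain the other values of $\kappa$ by scaling. We allow $\delta$ to decrease finitely many times. The operator
\[
\cL=i\partial_y+\partial_x^2-2\partial_x\quad\text{has the symbol}\quad\ell=-\eta-\xi^2-2i\xi=-2i\xi(1+iq).
\]
We have $|\ell|\approx|\xi|+|\eta|$ near the origin, and $|\ell|\gtrsim1$ away from it. The transpose $\cL'=-i\partial_y+\partial_x^2+2\partial_x$ has the symbol $2i\xi(1+ip)$. It is obtained from $\cL$ by the reflection $(x,y)\mapsto(-x,-y)$, so every construction below has a counterpart for $\cL'$, which we mark with a prime.

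We will use the following fact twice:
\begin{equation}\label{div}
f\in L^1,\quad f=\partial_xF_1+\partial_yF_2+\partial_x^2F_3,\quad F_j\in L^2\qquad\Longrightarrow\qquad\int f=0 .
\end{equation}
It holds because $\hat f$ is continuous, while $(|\xi|+|\eta|)^{-1}$ is not square integrable near the origin.

\subsection{The resolution space}
Let $\Sigma_j=[j,j+1]\times\R$, and define
\begin{align*}
\|f\|_N^2&=\sum_{j\in\Z}\|f\|_{L^1_xL^2_y(\Sigma_j)}^2,\\
\|w\|_W^2&=\sum_{j\in\Z}\Big(\|w\|^2_{L^2_xL^\infty_y(\Sigma_j)}+\|w\|^2_{L^\infty_xL^2_y(\Sigma_j)}+\|w_x\|^2_{L^\infty_xL^2_y(\Sigma_j)}\Big).
\end{align*}
H\"older's inequality gives
\begin{equation}\label{hold}
\begin{gathered}
\|f\|_N\leq\|f\|_2,\qquad\|w\|_2+\|w_x\|_2\les\|w\|_W,\qquad\|fw\|_N\leq\|f\|_2\|w\|_W,\\
\|w_1w_2\|_2+\|w_2\,\partial_xw_1\|_2\les\|w_1\|_W\|w_2\|_W .
\end{gathered}
\end{equation}
Let $\chi_0\in C_c^\infty(-2,2)$ be real, even and equal to $1$ on $[-1,1]$. Let $\chi$ be the multiplier $\chi_0(\xi)\chi_0(\eta)$.

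\begin{lemma}\label{Llin}
We have $\|\cL^{-1}(1-\chi)\theta\|_W+\|\chi\theta\|_2+\|\nabla\cL^{-1}\chi\theta\|_{L^2\cap L^\infty}\les\|\theta\|_N$.
\end{lemma}

\begin{proof}
The bound for $\chi\theta$ follows from Young's inequality in $x$. The symbols $\xi/\ell$ and $\eta/\ell$ are bounded on the support of $\chi$, so Bernstein's inequality controls the third term.

For the first term, let $G(x,\eta)$ be the inverse Fourier transform in $\xi$ of $(1-\chi)/\ell$. By the inequalities of Minkowski and Young, it suffices to show the following: for $f\in L^2(\R_y)$, the three norms of $G(x,D_y)f$ on $\Sigma_j$ are $\les\la j\ra^{-2}\|f\|_{L^2}$. We split $f$ into three frequency ranges.

For $|\eta|\leq4$, the functions $(1-\chi)/\ell$ and $\xi(1-\chi)/\ell+\xi/(1+\xi^2)$ are $O(\la\xi\ra^{-2})$, together with their $\xi$-derivatives. Hence $|G|+|\partial_xG|\les\la x\ra^{-2}$. We conclude by Plancherel's theorem and Bernstein's inequality in $y$.

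For $\eta>4$, let $r_\pm=1\pm\sqrt{1+\eta}$. Then
\[
G=-\frac{e^{r_+x}\one_{x<0}+e^{r_-x}\one_{x>0}}{2\sqrt{1+\eta}},\qquad|G|+|\partial_xG|\les e^{-|x|}.
\]
This gives the $L^\infty_xL^2_y$ bounds. Also $\|G(x,\cdot)\|_{L^2(\eta>4)}\les|x|^{-1/4}e^{-|x|/2}$, which gives the $L^2_xL^\infty_y$ bound by Cauchy--Schwarz.

For $\eta<-4$, let $\lambda=\sqrt{-1-\eta}$. Then $G=-e^x\lambda^{-1}\sin(\lambda x)\one_{x<0}$, and the $L^\infty_xL^2_y$ bounds follow in the same way. Changing variables from $\eta$ to $\lambda$, we find
\[
|G(x,D_y)f|\les e^{-|x|}\sum_\pm\Big|\int_{\sqrt3}^\infty e^{\pm ix\lambda-iy\lambda^2}\hat f(-1-\lambda^2)\,d\lambda\Big| .
\]
We now use the Kenig--Ruiz maximal estimate \cite{KR}, \cite[Theorem 2.5]{KPV}:
\[
\Big\|\int e^{ix\lambda-iy\lambda^2}F(\lambda)\,d\lambda\Big\|_{L^4_xL^\infty_y}\les\||\lambda|^{1/4}F\|_{L^2}.
\]
Since $\int_{\sqrt3}^\infty\lambda^{1/2}|\hat f(-1-\lambda^2)|^2d\lambda\les\|f\|_{L^2}^2$, the remaining bound follows.
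\end{proof}

\subsection{Construction of $\beta$}
We look for a solution of $(\cL+u)\mu=0$ of the form
\[
\mu=e^\phi(1+w),\qquad\phi=\cL^{-1}\chi\theta,\qquad w=\cL^{-1}(1-\chi)\theta .
\]
Set $a=\partial_x\cL^{-1}\chi\theta$, which stands for $\phi_x$. The equation for $\mu$ becomes
\begin{equation}\label{fix}
\theta=-u-\cQ,\qquad\cQ=a^2+2aw_x+(\chi\theta+a^2+u)w .
\end{equation}
The function $\phi$ itself does not appear here. By Lemma \ref{Llin} and \eqref{hold}, $\cQ$ is a bounded polynomial in $(\theta,u)\in N\times L^2$, with values in $N\cap L^1$ and with no terms of degree less than two. So for $\|u\|_2<\delta$, equation \eqref{fix} has a unique small solution $\theta\in N$. It depends holomorphically on $u$, and
\begin{equation}\label{thb}
\|\theta\|_N\les\|u\|_2,\qquad\|\cQ\|_{N\cap L^1}\les\|u\|_2^2 .
\end{equation}
We define $\beta(u)=\int\cQ$. This function is holomorphic. It is translation invariant by the uniqueness of $\theta$. The Cauchy estimates give $\|\nabla\beta(u)\|_2\les\|u\|_2$.

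\begin{lemma}\label{Lgrad}
If $u\in C_c^\infty$ and $\|u\|_2<\delta$, then $\mu$ is bounded, $\nabla\mu\in H^\infty$, and
\[
\beta(u)=\int u(\mu-1)=\int u(\mu'-1),\qquad\nabla\beta(u)=g-1,\quad\text{where }g:=\mu\mu' .
\]
\end{lemma}

\begin{proof}
Now $\theta\in L^1$, and $1/\ell\in L^{4/3}_{loc}$. So $\phi$ is well defined in $L^4\cap L^\infty$, and it is smooth. Hence $\mu-1\in L^2+L^4$ and $(\cL+u)\mu=0$.

The function $u\mu$ is in $L^2$ and has compact support, so $\cL^{-1}(u\mu)\in L^2+L^4$. An element of $L^2+L^4$ annihilated by $\cL$ is a polynomial, hence zero. Therefore
\begin{equation}\label{int}
\mu=1-\cL^{-1}(u\mu).
\end{equation}
Since $\partial_x\cL^{-1}$ is bounded on $L^2$, induction gives $\partial_x^j\mu\in L^2$ for all $j\geq1$. The equation then gives $\nabla\mu\in H^\infty$, and so $\mu$ is bounded.

Next, $\mu-1-\phi-w=(e^\phi-1-\phi)+(e^\phi-1)w$ is in $L^2$, and $\cL$ maps it to $-u\mu-\theta\in L^1$. By \eqref{div}, $\int u\mu=-\int\theta=\int u+\beta(u)$.

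Let $u_1$ be a second such potential, with Jost function $\mu_1$. By \eqref{int} and its primed version,
\[
\int u\mu'\mu_1=\int u\mu'-\la u\mu',\cL^{-1}(u_1\mu_1)\ra,\qquad\int u_1\mu_1\mu'=\int u_1\mu_1-\la u_1\mu_1,\cL'^{-1}(u\mu')\ra .
\]
The two pairings are equal. Taking $u_1=u$ shows that $\int u\mu=\int u\mu'$. In general we then get
\[
\beta(u_1)-\beta(u)=\int(u_1-u)(\mu_1\mu'-1).
\]
Take $u_1=u+sf$ with $f\in C_c^\infty$ and let $s\to0$. Then $\theta_1\to\theta$ in $N\cap L^1$, so $\mu_1\to\mu$ in $L^2_{loc}$. This gives the formula for the gradient.
\end{proof}

For $\kappa\neq0$ let $u^\kappa(x,y)=\kappa^{-2}u(x/\kappa,y/\kappa^2)$, so that $\|u^\kappa\|_2=|\kappa|^{-1/2}\|u\|_2$. We define
\[
\beta_\kappa(u)=|\kappa|^{-1}\beta(u^\kappa),\qquad\text{so that}\quad\nabla\beta_\kappa(u)(x,y)=\nabla\beta(u^\kappa)(\kappa x,\kappa^2y).
\]
This change of variables divides $(p,q)$ by $\kappa$, and it reduces (i), (ii) and (iii) to the case $\kappa=1$.

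The map $Jf(x,y)=\overline{f(-x,y)}$ intertwines $\cL$ and $\cL'$, so $\mu'(Ju)=J\mu(u)$. By Lemma \ref{Lgrad} and density, $\beta(Ju)=\overline{\beta(u)}$. For real $u$ we have $u^{-\kappa}=Ju^\kappa$, which gives $\beta_{-\kappa}(u)=\overline{\beta_\kappa(u)}$.

In the rest of this section $u\in C_c^\infty$. The conclusions extend to all $u$ by density, since $\nabla\beta$ is continuous with values in $L^2$.

\subsection{Proof of (i)}
Write $g=e^h(1+w)(1+w')$ with $h=\phi+\phi'$. By Lemmas \ref{Llin} and \ref{Lgrad},
\[
\|\nabla h\|_{L^2\cap L^\infty}+\|w\|_W+\|w'\|_W+\|g-1\|_2\les\|u\|_2 .
\]
Every unit square therefore contains a point at which $g-1$, $w$ and $w'$ are all $O(\delta)$. At such a point $|e^h|\leq2$. The gradient bound then gives $|e^h|\leq3$ everywhere. Using \eqref{hold} we obtain
\begin{equation}\label{eh}
\|e^h-1\|_2=\|g-1-e^h(w+w'+ww')\|_2\les\|u\|_2
\end{equation}
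and
\[
\|g_x\|_2\les\|h_x(1+w)(1+w')\|_2+\|w_x(1+w')\|_2+\|(1+w)w'_x\|_2\les\|u\|_2 .
\]
So $\partial_x\nabla\beta$ is bounded with values in $L^2$, and it is holomorphic when paired with test functions. It is therefore holomorphic, and the Cauchy estimates bound its derivative on a smaller ball. \qed

\subsection{Proof of (ii) and (iii)}
Let $k=\mu_x\mu'-\mu\mu'_x$. The equations for $\mu$ and $\mu'$ give $(i\partial_y-2\partial_x)g+\partial_xk=0$, that is,
\[
g-1=(2+i(p+q))^{-1}k .
\]
We have $k=(a+w_x)-(a'+w'_x)+\mathcal R$, where
\[
\mathcal R=(g-1)(a-a')+\big(e^h(1+w')-1\big)w_x-\big(e^h(1+w)-1\big)w'_x .
\]
By \eqref{eh}, $\|\mathcal R\|_1\les\|u\|_2^2$. By \eqref{fix},
\[
a+w_x=\frac{u+\cQ}{2(1+iq)},\qquad a'+w'_x=-\frac{u+\cQ'}{2(1+ip)} .
\]
Combining these identities, we arrive at
\begin{equation}\label{exact}
\widehat{g-1}-m_1\hat u=\frac1{2+i(p+q)}\Big(\frac{\hat\cQ}{2(1+iq)}+\frac{\widehat{\cQ'}}{2(1+ip)}+\hat{\mathcal R}\Big).
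\end{equation}
The right side is $O(\|u\|_2^2)$ in $L^\infty$. Hence the derivative of $\nabla\beta$ at $0$ is $m_1$. By holomorphy,
\begin{equation}\label{glin}
\|g-1-m_1u\|_2\les\|u\|_2^2,
\end{equation}
and (ii) follows by integrating along the segment from $0$ to $u$.

For (iii), set $\sigma=\sigma_1(u)+\|u\|_2^2\les\|u\|_2$. By \eqref{thb}, $\theta=-u+O(\|u\|_2^2)$ in $N$, and $\chi=1$ where $|p|+|q|\leq1$. So Lemma \ref{Llin} and \eqref{glin} give
\[
\|w\|_W+\|w'\|_W+\|a-\tfrac u2\|_2+\|a'+\tfrac u2\|_2+\|g-1-\tfrac u2\|_2\les\sigma .
\]
Consequently
\[
\|\cQ-\tfrac14u^2\|_1+\|\cQ'-\tfrac14u^2\|_1+\|\mathcal R-\tfrac12u^2\|_1\les\sigma\|u\|_2 .
\]
The coefficients of these three terms in \eqref{exact} are bounded, and they equal $\frac14,\frac14,\frac12$ up to $O(|p|+|q|)$. Since $\frac1{16}+\frac1{16}+\frac14=\frac38$, we obtain (iii). \qed

\subsection{Proof of (iv)}
The case $\kappa=\varkappa$ is clear, so assume $d:=\kappa-\varkappa\neq0$. Let $\mu_\kappa,\mu'_\kappa$ be the rescaled Jost functions. They solve
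\[
(i\partial_y+\partial_x^2-2\kappa\partial_x+u)\mu_\kappa=0,\qquad(-i\partial_y+\partial_x^2+2\kappa\partial_x+u)\mu'_\kappa=0,
\]
and $g_\kappa=\mu_\kappa\mu'_\kappa$ satisfies $g_\kappa-1=\nabla\beta_\kappa\in L^2\cap L^\infty$. Set
\[
n_1=\mu_\kappa\mu'_\varkappa,\qquad k_1=\mu'_\varkappa\,\partial_x\mu_\kappa-\mu_\kappa\,\partial_x\mu'_\varkappa ,
\]
and define $n_2,k_2$ by exchanging $\kappa$ and $\varkappa$. By Lemma \ref{Lgrad}, the $n_j$ are bounded, while $\nabla n_j$ and $k_j$ are in $H^\infty$. With $Z=i\partial_y-(\kappa+\varkappa)\partial_x$, direct computations give
\begin{gather*}
Zn_1+(\partial_x-d)k_1=0,\qquad Zn_2+(\partial_x+d)k_2=0,\\
k_1n_2-k_2n_1=g_\varkappa\partial_xg_\kappa-g_\kappa\partial_xg_\varkappa .
\end{gather*}

The operator $(\partial_x-d)^{-1}$ is convolution in $x$ with an integrable kernel. Let $\Omega=(\partial_x-d)^{-1}n_1$. Then $\Omega$ is bounded, $\Omega_x\in L^2$ and $k_1=-Z\Omega$. The equation for $n_2$ now gives
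\[
k_1n_2-k_2n_1=-Z(\Omega n_2)-\partial_x(\Omega k_2).
\]
Here $\Omega k_2\in L^2$. Since $d\,\Omega=\Omega_x-n_1$ and $n_1n_2=g_\kappa g_\varkappa$, we also have
\[
d\,\Omega n_2+1=\Omega_xn_2-(g_\kappa g_\varkappa-1)\in L^2 .
\]
It follows that the integrable function
\[
(g_\varkappa-1)\partial_xg_\kappa-(g_\kappa-1)\partial_xg_\varkappa=k_1n_2-k_2n_1-\partial_x(g_\kappa-g_\varkappa)
\]
is the divergence of an $L^2$ vector field. By \eqref{div} its integral vanishes. That integral equals $-2\la\nabla\beta_\kappa,\partial_x\nabla\beta_\varkappa\ra$, and the proof of Proposition \ref{Pbeta} is complete. \qed

\appendix
\section{Regular solutions}

For completeness we include two standard facts, in the form used above.

\begin{lemma}\label{Lloc}
For real $u_0\in H^3$ there is a regular solution on $[-T,T]$, with $T\gtrsim\|u_0\|_{H^3}^{-1}$.
\end{lemma}

\begin{proof}
Solve the ODE $\partial_tu_R=\Pi_RX(u_R)$ with $u_R(0)=\Pi_Ru_0$, in the range of $\Pi_R$. Since $L$ is skew-adjoint, the usual energy estimate gives $|\frac d{dt}\|u_R\|_{H^3}|\les\|u_R\|_{H^3}^2$. So the $u_R$ are bounded in $H^3$ on $[-T,T]$.

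We have $\|(1-\Pi_R)\partial_xf\|_2\les R^{-1}\|f\|_{H^2}$. Hence $u_R$ solves \eqref{KP} with an error $O(R^{-1})$ in $L^2$. The $L^2$ energy estimate for differences shows that $u_R$ converges in $C_tL^2$, and by interpolation it converges in $C_tH^2$.
\end{proof}

\begin{lemma}\label{Lws}
Let $u,v$ be solutions on $I\ni0$ with the same initial data. If $\|u(t)\|_2$ is constant and $v,v_x\in L^1_{loc}(I;L^\infty)$, then $u=v$.
\end{lemma}

\begin{proof}
Let $J_\epsilon=e^{\epsilon\Delta}$. By the Duhamel formula, $e^{-tL}J_{\epsilon/2}u$ and $e^{-tL}J_{\epsilon/2}v$ are $C^1$ with values in $L^2$, and
\[
\frac d{dt}\la J_\epsilon u,v\ra=3\la u^2,J_\epsilon v_x\ra-6\la J_\epsilon u,vv_x\ra .
\]
Integrate in time, let $\epsilon\to0$, and use $\int v^2v_x\,dxdy=0$. This gives
\[
\la u(t),v(t)\ra=\|u_0\|_2^2+3\int_0^t\!\!\int v_x(u-v)^2 .
\]
Taking $u=v$ in this identity shows that $\|v(t)\|_2$ is constant. Therefore $\|(u-v)(t)\|_2^2=-6\int_0^t\int v_x(u-v)^2$, and Gronwall's inequality gives $u=v$.
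\end{proof}

\end{document}
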